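\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{theorem}{\textsf{Theorem}}
\newtheorem{lemma}{\textsf{Lemma}}
\newtheorem{proposition}{\textsf{Proposition}}
\newenvironment{proof}[1][\textsf{Proof. }]{\textbf{#1}}{$\square$}
\newcommand{\Vol}{\mathrm{Vol}\,}
\newcommand{\V}{\mathscr{V}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\wM}{\widehat{M}}

\begin{document}

\title{\large \textsf{\textbf{Dihedral angles and the volume of a compact hyperbolic 3-manifold: the generalised Casson conjecture}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let a closed hyperbolic 3-manifold be presented as a Dehn filling of an ideally triangulated manifold. We prove that every angle structure with angular holonomy $2\pi$ along the filling slopes has volume at most that of the closed manifold. This is the generalised Casson conjecture. No assumption is made on the triangulation or on the isotopy class of the filling cores. We deduce the same inequality for truncated tetrahedra and compact manifolds with totally geodesic boundary. In both cases equality holds only if the tetrahedra glue up to the hyperbolic metric.

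\medskip
{\textsf{\textbf{Key words}}: hyperbolic volume, angle structure, Dehn filling, truncated tetrahedron, state integral.}
\end{abstract}

\parindent=0pt
\parskip=4pt

\section{Introduction}

In the projective model, the hyperbolic space $\mathbb{H}^3$ is an open ball. A tetrahedron is \textit{ideal} if its vertices lie on the boundary sphere. Its opposite edges then have equal dihedral angles $\theta_1,\theta_2,\theta_3$, with sum $\pi$, and its volume is
\[
\Lambda(\theta_1)+\Lambda(\theta_2)+\Lambda(\theta_3),\qquad \Lambda(\theta)=-\int_0^\theta\log(2\sin t)\,dt .
\]
If the vertices lie outside the closed ball and all edges meet $\mathbb{H}^3$, we cut the vertices off by their polar planes and obtain a \textit{truncated} tetrahedron. Any six positive angles whose sum at each vertex is less than $\pi$ determine exactly one such tetrahedron \cite{BB}. Dilogarithm formulas for the volume in terms of the angles were found by J.~Murakami and M.~Yano \cite{MY} and A.~Ushijima \cite{Ushijima}. A.~Kolpakov and J.~Murakami \cite{KM} extended them to the case where two polar planes intersect.

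A main use of such formulas is to find the volume of a manifold built from tetrahedra. It is easy to ask that the angles add up to $2\pi$ around every edge, since these conditions are linear. A positive solution is called an \textit{angle structure}. A closed manifold is described by an ideal triangulation of a link complement, with one more linear condition for each meridian. If the total volume has a critical point among the angle structures, then, by a theorem of A.~Casson and I.~Rivin, this point is the maximum and gives the hyperbolic metric \cite{FG}. Often there is no critical point, and the tetrahedra never fit together.

Casson conjectured, for cusped manifolds, that the total volume is a lower bound for the hyperbolic volume even then \cite[Conjecture~9.22]{Purcell}. The version for Dehn fillings is known as the \textit{generalised Casson conjecture}, see \cite[Section~6.4]{FG} and \cite[Conjecture~4.7]{FPS}. We prove it in Theorem~\ref{thmFilling}. In Theorem~\ref{thmTruncated} we deduce the corresponding statement for truncated tetrahedra.

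H.~Ge \cite{Ge} has shown that every cusped hyperbolic 3-manifold has a geometric ideal triangulation, which says nothing about its other triangulations. The compact case has a further difficulty. The link need not be isotopic to a union of geodesics, and even a geodesic may admit no positive spun triangulation, by D.~Futer, J.~Purcell and S.~Schleimer \cite{FPS}. So there may be no triangulation of the link complement with which the given one could be compared.

The relation between Casson's conjecture and the decay of state integrals was studied by F.~Ben Aribi and K.~H.~Wong \cite{BW}. For the asymptotics of such integrals on geometric triangulations see also \cite{LMSWY, Wong}. We use the tetrahedral weight of R.~Kashaev, F.~Luo and G.~Vartanov \cite{KLV}. The invariance results of \cite{KLV, LMSWY} need positive angles on both sides of each move. We insert into the integral a formal difference operator attached to the hyperbolic structure. The result is defined whether or not there is an angle structure. It survives both Pachner moves and a local Dehn filling move, and the latter lets us remove the link altogether.

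\section{Preliminaries}

Let $M$ be a compact connected oriented 3-manifold bounded by tori, called \textit{cusps}, and let $\tau$ be an ideal triangulation of $M$ with $n$ tetrahedra. In each tetrahedron we number the pairs of opposite edges so that their shape parameters are $z$, $1/(1-z)$, $1-1/z$. An \textit{angle assignment} $\theta$ gives each tetrahedron a real triple with sum $\pi$. We use the first two entries as coordinates, so that $\theta\in\mathbb{R}^{2n}$, and put $\omega=\sum d\theta_1\wedge d\theta_2$. Let $\mathscr{P}$ be the open polytope of positive assignments, and let $\V(\theta)$ be the sum of $\Lambda$ over all $3n$ angles.

The \textit{angular holonomy} $H(s)$ of an oriented simple normal curve $s$ on a cusp is the sum of the angles it cuts off on its left minus the sum of those on its right. If all edge sums are $2\pi$ and $s$ is essential, then $H(s)$ depends only on the slope. Suppose that some cusps are \textit{marked} by oriented slopes $s_j$. Let $\wM$ be the result of Dehn filling along them. Let $\mathscr{G}$ be the affine space of assignments with all edge sums and all $H(s_j)$ equal to $2\pi$, and let $N$ be the parallel linear space. The \textit{angle structures} of the marked triangulation are the points of $\mathscr{P}\cap\mathscr{G}$. They lift to every finite cover of $\wM$.

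\begin{proposition}[\cite{FG}]\label{propCR}
The Hessian of $\V$ is negative definite on $\mathscr{P}$. An angle structure is critical for $\V|_{\mathscr{G}}$ if and only if its tetrahedra glue up to a metric whose completion is the complete hyperbolic metric of $\wM$. The numbers $H(s_j)$ can be varied independently without changing the edge sums.
\end{proposition}

A \textit{labelling} of a compact connected 3-manifold with boundary is an equivariant map from the set of boundary components of its universal cover to a set on which the fundamental group acts. An ideal triangulation is \textit{essential} if every lifted edge has different labels at its ends. It is \textit{flippable} if, moreover, it stays essential after some 2--3 move.

\begin{proposition}[{\cite[Theorem~3.1]{KSS1}, \cite{KSS2}}]\label{propKSS}
Suppose that the labelling has infinite image. Then an essential triangulation exists. An essential triangulation in which no tetrahedron is glued to itself is flippable. Any two flippable triangulations are joined by 2--3 and 3--2 moves through essential triangulations.
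\end{proposition}

\begin{proposition}[\cite{LST, Hamilton}]\label{propCovers}
A cusped hyperbolic 3-manifold has a finite cover with a geometric ideal triangulation. In the fundamental group of a closed or cusped hyperbolic 3-manifold, every abelian subgroup is an intersection of subgroups of finite index.
\end{proposition}

We use two kinds of \textit{reduction} $\tau\to\tau'$. Each comes with an affine function $h$, a vector $\nu\in\mathbb{Z}^{2n}$ and a map $\rho$ from the hyperplane $h=2\pi$ onto the angle assignments of $\tau'$. Primes will always refer to $\tau'$.

\textit{The 3--2 move.} Let the three tetrahedra have first and second angles $a_j,b_j$, and let $h$ be the sum of their third angles, which lie at the central edge. The two new tetrahedra get the angles $(a_2+b_3,\,a_1+b_2,\,a_3+b_1)$ and $(a_1+b_3,\,a_2+b_1,\,a_3+b_2)$. The vector $\nu$ lowers each $a_j$ and raises each $b_j$ by $1$.

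\textit{The filling move.} Call a marked cusp \textit{standard} if it meets only two tetrahedra $a,b$, these form the cone over a torus with one vertex at an unmarked cusp, and for $j=1,2,3$ the edge of this torus that has number $j$ in $a$ and $b$ meets the marked slope $j$ times. Write $a_j,b_j$ for the angles. Up to exchanging $a$ and $b$, the holonomy of the slope is
\[
h=(2a_1-a_2)-(2b_1-b_2).
\]
Replace the cone by the one-tetrahedron solid torus $c=[0123]/([012]\sim[123])$. This performs the Dehn filling \cite{GS}. The angle sums $w_j=a_j+b_j$ at the three edges of the torus are preserved if $c$ gets the angles
\begin{equation}\label{eqFill}
(c_1,c_2,c_3)=\Big(\frac{w_1-w_3}{2},\ \frac{w_2}{2},\ w_3\Big).
\end{equation}
Note that $c_1=a_2+2b_1$ when $h=2\pi$. The vector $\nu$ adds $(1,2,-3)$ to the angles of $a$ and subtracts it from those of $b$.

For both moves the formulas show the following. The map $\rho$ preserves positivity, its fibres are parallel to $\nu$, and $\mathscr{G}=\rho^{-1}(\mathscr{G}')$. We have $dh=\pm\omega(\nu,\cdot)$, and $\rho$ identifies the lattice $(\nu^{\perp}\cap\mathbb{Z}^{2n})/\mathbb{Z}\nu$ with $\mathbb{Z}^{2n-2}$, preserving $\omega$. Finally, the hyperplane $h=2\pi$ meets $\mathscr{P}$.

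For $\hbar>0$, the hyperbolic gamma function with periods $\pi$ and $\hbar$ is given in the strip $0<\Re\theta<\pi+\hbar$ by
\begin{equation}\label{eqG}
\log G(\theta)=\int_0^\infty\left(\frac{\sinh((\pi+\hbar-2\theta)t)}{2\sinh(\hbar t)\sinh(\pi t)}-\frac{\pi+\hbar-2\theta}{2\pi\hbar t}\right)\frac{dt}{t}.
\end{equation}

\begin{proposition}[{\cite[Section~3]{KLV}}]\label{propPentagon}
We have $G(\theta+\hbar)=2\sin\theta\;G(\theta)$ and $G(\theta)G(\pi+\hbar-\theta)=1$. If $a_j,b_j$ have positive real parts and $\sum_{j=1}^3(a_j+b_j)=\pi+\hbar$, then
\[
\int_{\mathbb{R}}\prod_{j=1}^3G(a_j-it)\,G(b_j+it)\,dt=\sqrt{\pi\hbar}\,\prod_{j,l=1}^3G(a_j+b_l).
\]
\end{proposition}

\section{Volume inequality}

\begin{theorem}\label{thmFilling}
Let $\tau$ be any marked ideal triangulation of $M$, and suppose that the filled manifold $\wM$, closed or not, is hyperbolic of finite volume. Then every angle structure $\alpha\in\mathscr{P}\cap\mathscr{G}$ satisfies
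\[
\V(\alpha)\leq\Vol\wM .
\]
Equality holds if and only if the tetrahedra with angles $\alpha$ glue up to a metric whose completion is the hyperbolic metric of $\wM$.
\end{theorem}

\begin{theorem}\label{thmTruncated}
Let $Y$ be a compact connected oriented hyperbolic 3-manifold with non-empty totally geodesic boundary, and take any ideal triangulation of $Y$. Give each tetrahedron the dihedral angles of a truncated tetrahedron $T_j$, so that the angles around every edge add up to $2\pi$. Then
\[
\sum_j\Vol T_j\leq\Vol Y .
\]
Equality holds if and only if the $T_j$ glue up to the metric of $Y$.
\end{theorem}

\textbf{Note.} By passing to a manifold cover, Theorem~\ref{thmFilling} extends to $H(s_j)=2\pi/n_j$ and the hyperbolic orbifold with these cone angles. Other cone angles are not treated here. If no cusp is marked, the theorem is Casson's original conjecture.

\bigskip
\textbf{3.1 Preceding lemmas.} The first three lemmas connect $\tau$ to a geometric triangulation of $\wM$. In them we assume that $\tau$ has an angle structure $\alpha$ and at least one unmarked cusp. Lemma~\ref{lemmaAtoroidal} combines the combinatorial area of Casson and Lackenby \cite{Lackenby} with a form of Thurston's spinning, cf.\ \cite{Walsh}.

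\begin{lemma}\label{lemmaAtoroidal}
Let $W$ be either $\wM$, or $\wM$ minus an open neighbourhood of an edge with both ends on unmarked cusps. Then $W$ is irreducible, and every incompressible torus in $W$ is parallel to a boundary component.
\end{lemma}
\begin{proof}
By Proposition~\ref{propCR} we may perturb $\alpha$ so that all $H(s_j)>2\pi$. Cut off the vertices of the tetrahedra, so that each has four hexagons, four cusp triangles, six long edges and twelve short edges. A surface in $M$ is \textit{normal} if it meets the tetrahedra in discs and the faces in arcs, and no arc joins an edge to itself or a long edge to an adjacent short one. For a normal disc $\Delta$ with $k$ sides in cusp triangles put
\[
\mathrm{area}\,\Delta=\sum(\pi-\alpha_e)+k\pi-2\pi,
\]
where the sum runs over its corners on long edges $e$. The areas of the discs of a surface add up to $-2\pi$ times its Euler characteristic. A \textit{bigon} is a disc that encircles one long edge. It has two cusp sides and area zero.

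We claim that for every other normal disc
\begin{equation}\label{eqArea}
\mathrm{area}\,\Delta\ \geq\ \text{the sum of the angles cut off by its cusp sides}.
\end{equation}
Push each cusp side across the corner it cuts off. Then $\partial\Delta$ becomes a closed walk in the graph dual to the boundary of the tetrahedron. If the edge dual to $e$ has length $\pi-\alpha_e$, then (\ref{eqArea}) says that the walk has length at least $2\pi$. Cycles with three edges have length $2\pi$, and those with four edges are longer. A walk whose image is a tree with at least two edges runs twice over each of two adjacent edges, so it is also longer. A walk along a single edge comes from a bigon. This proves the claim.

In particular, there is no normal sphere, and every normal torus is the link of a cusp. So $M^\circ=W\cap M$ is irreducible, and its incompressible tori are parallel to cusps.

Suppose that $W$ contains an essential sphere, or that it is irreducible and contains an essential torus. Choose such a surface $S$ meeting the filling solid tori in as few meridian discs as possible. Then $S^\circ=S\cap M^\circ$ has non-empty boundary, and it is incompressible and boundary-incompressible. Orient each boundary curve as the slope $s_j$.

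Isotope $S^\circ$ to meet the long edges as little as possible. The edges of a triangulation with positive angles are not homotopic into $\partial M$ \cite[Theorem~6.1]{HRST}. Hence each step of the usual normalisation either lowers the number of these intersection points or takes place away from the long edges. So $S^\circ$ can be made normal without moving its boundary across a vertex of a cusp.

Count a cusp side as $+1$ or $-1$ according as its corner lies on the left or on the right. Consider all the bigons around one long edge of one tetrahedron. If their cusp sides have a positive total, push them all across that edge and normalise again. The number of points on long edges is unchanged, and the net number of vertices that $\partial S^\circ$ has crossed leftwards increases.

We show that this process stops. By (\ref{eqArea}), the number of cusp sides of discs other than bigons is bounded. The cusp sides of bigons come in runs around a single vertex. These runs have bounded length, because a simple closed normal curve cannot spiral. Hence $S^\circ$ meets the union of all long and short edges a bounded number of times.

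Now follow the tree dual to the preimage of $S^\circ$ in the universal cover of $M^\circ$ along the isotopy. A point on a lift of an unmarked cusp stays at the same vertex of the tree. On a lift of a marked cusp, different lines over $\partial S^\circ$ lie in different lifts of $S^\circ$, by boundary-incompressibility. So a vertex of that cusp which has been crossed a net $k$ times has moved a distance $|k|$ in the tree. A fixed edge path joins it to an unmarked cusp and meets $S^\circ$ a bounded number of times. Therefore $k$ is bounded, and the process stops.

At the end, the bigons contribute at most zero to the holonomy of $\partial S^\circ$. By (\ref{eqArea}), the area of $S^\circ$ is then at least the total holonomy, which exceeds $2\pi$ times the number of boundary curves. Thus $S$ has negative Euler characteristic, a contradiction.
\end{proof}

Now let $\wM=\mathbb{H}^3/\Gamma$ be hyperbolic.

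\begin{lemma}\label{lemmaEssential}
The cores of the filling solid tori represent loxodromic elements of $\Gamma$. Label each boundary component of the universal cover of $M$ by the maximal abelian subgroup of $\Gamma$ containing the image of its stabiliser. Then $\tau$ is essential.
\end{lemma}
\begin{proof}
Suppose that a core is trivial or parabolic, and let $\Gamma_0$ be a cusp subgroup containing it. In the cover of $\wM$ given by $\Gamma_0$, the core has a closed lift. This lift lies in a collar $U$ of the compact boundary component.

Suppose instead that an edge has the same label $\Gamma_0$ at both ends. In the cover given by $\Gamma_0$, the edge together with the cores or the cusp at its ends has a compact lift. This lift lies in a solid torus or a collar $U$ carrying $\Gamma_0$.

In both cases $U$ embeds in a finite cover of $\wM$, by Proposition~\ref{propCovers}. In this cover, unmark the cusps of the chosen lifts of cores, and remove the chosen edge if there is one. Lemma~\ref{lemmaAtoroidal} applies to the resulting manifold $W$. The torus cutting off $U$ does not lie in a ball, since it carries $\Gamma_0$. Hence one of its sides in $W$ is a solid torus or a thickened torus. This is not the outer side, since the finite cover has non-abelian fundamental group. It is not the inner side, which has three boundary tori in the first case and a boundary component of genus two in the second.
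\end{proof}

Since $\Gamma$ is discrete and torsion-free, different labels have no common fixed point on the sphere at infinity. We label the cusps of $\wM$ in the same way.

\begin{lemma}\label{lemmaChain}
After passing to a finite cover of $\wM$, the triangulation $\tau$ can be changed into a geometric ideal triangulation of $\wM$ by 2--3, 3--2 and filling moves, through essential triangulations.
\end{lemma}
\begin{proof}
A gluing of a tetrahedron to itself takes some vertex to another one, so it is non-trivial in $\Gamma$ by Lemma~\ref{lemmaEssential}. By Proposition~\ref{propCovers}, we may therefore assume that $\tau$ has no such gluings, that $\wM$ has at least two cusps, and that it has a geometric triangulation $\tau_0$. Then $\tau$ is flippable. So is $\tau_0$, since two adjacent geometric tetrahedra have five distinct vertices.

Choose an unmarked cusp $C$, and drill out of $M$ disjoint arcs joining the marked cusps to $C$. This merges these cusps into one boundary component $\Sigma$. Give all lifts of $\Sigma$ one and the same new label, and keep the labels of the other cusps. By Proposition~\ref{propKSS}, the drilled manifold has an essential triangulation. Let $P$ be its dual spine.

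On each marked torus choose a theta graph that misses the drilled tube and is dual to the two triangles of a standard cusp. Add to $P$ these tori, together with the mapping cylinders of the retractions of the theta graphs to $P$, taken in general position. All faces of the resulting polyhedron are discs. Attach an outer collar to each marked torus. The complementary regions are then collars of the cusps, so we have a special spine of $M$. In the dual triangulation $\tau_1$ all marked cusps are standard.

The triangulation $\tau_1$ is essential. Indeed, a face inside $P$ either keeps its two labels or separates $C$ from another cusp. A face in a marked torus separates a marked cusp from $C$. A face in a mapping cylinder separates a lift of $C$ from its image under $\gamma$, $\gamma^2$ or $\gamma^3$, where $\gamma$ is a loxodromic core.

Filling moves turn $\tau_1$ into an essential triangulation $\tau_2$ of $\wM$. Both are flippable. In $\tau_1$, use the face between $a$ and $b$ over the third edge of the torus: the new edge joins a lift of $C$ to its image under $\gamma$. In $\tau_2$, use a boundary face of $c$: the new edge joins $C$ to another cusp. Proposition~\ref{propKSS} now joins $\tau$ to $\tau_1$ and $\tau_2$ to $\tau_0$. If no cusp is marked, it joins $\tau$ to $\tau_0$ directly.
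\end{proof}

\medskip
We turn to state integrals. From now on $\tau$ is any of the finitely many marked triangulations in such a chain. It has $\mathscr{G}\neq\emptyset$, but it need not have an angle structure. Put
\[
F(\theta)=\prod_{T}G(\theta_1)\,G(\theta_2)\,G(\pi+\hbar-\theta_1-\theta_2),\qquad \mathscr{G}_\hbar=(1+\hbar/\pi)\,\mathscr{G},\qquad q=e^{i\hbar}.
\]
Thus $\pi$ is replaced by $\pi+\hbar$ in all linear conditions. Let $S_j$ be the operator that shifts $\theta_j$ by $\hbar$. For every tetrahedron and each sign define
\[
x^{\pm}=e^{\pm i\theta_1}S_2,\qquad y^{\pm}=e^{\mp i\theta_2}S_1,\qquad D^{\pm}=x^{\pm}+y^{\pm}-1 .
\]
Then $y^\pm x^\pm=q^{\pm2}x^\pm y^\pm$, while operators with different signs or in different tetrahedra commute. We have $D^\pm F=0$, because $e^{\pm i\theta_1}\sin\theta_2+e^{\mp i\theta_2}\sin\theta_1=\sin(\theta_1+\theta_2)$.

Fix an integer $d$ such that each of our spaces $\mathscr{G}$ meets $\frac{\pi}{d}\mathbb{Z}^{2n}$, and let $\mathscr{O}=\Qb[q^{\pm1/d}]$. Let $\T$ be the $\mathscr{O}$-algebra generated by all $x^\pm,y^\pm$ and their inverses. A \textit{monomial} of $\T$ has exponents $k^+,k^-\in\mathbb{Z}^{2n}$ and acts by
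\begin{equation}\label{eqMonomial}
f(\theta)\ \mapsto\ c\,e^{i\omega(\theta,\,k^+-k^-)}f\big(\theta+\hbar(k^++k^-)\big),\qquad c\in\mathscr{O}^\times .
\end{equation}
Let $\mathscr{N}$ be the group of monomials that act on $\mathscr{G}_\hbar$ as pure translations. This means that $k^++k^-\in N$ and that the factor in front of $f$ equals $1$ on $\mathscr{G}_\hbar$. Their exponents form a primitive Lagrangian sublattice for the unimodular form $\omega\oplus(-\omega)$. So $\mathscr{N}$ has a basis $K_1,\dots,K_{2n}$, and there are commuting monomials $L_1,\dots,L_{2n}$ with $L_jK_l=q^{2\delta_{jl}}K_lL_j$. Together with their inverses they generate $\T$.

A \textit{critical point} is a $\Qb$-algebra homomorphism $\chi:\T\to\Qb$ with
\[
\chi(q^{1/d})=1,\qquad\chi(K_j)=1,\qquad\chi(D^\pm)=0 .
\]
It is \textit{non-degenerate} if, for $q^{1/d}=1$, the $4n$ Laurent polynomials $K_j-1$ and $D^\pm$ have independent differentials at $\chi$. For $\alpha\in\mathscr{P}$, let $\chi_\alpha:\T\to\mathbb{C}$ send $q^{1/d}$ to $1$, $D^\pm$ to $0$, and $x^\pm$ to $e^{\pm i\alpha_1}\sin\alpha_2/\sin\alpha_3$. These last values are the shape parameter and its conjugate.

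\begin{lemma}\label{lemmaEstimate}
Let $X\in\T$, $\alpha\in\mathscr{P}$ and $\beta=(1+\hbar/\pi)\alpha$. There are $C,\delta>0$, locally uniform in $\alpha$, such that for small $\hbar$ and all $\eta\in\mathbb{R}^{2n}$
\[
|XF(\beta+i\eta)|\leq C\exp\Big(-\frac{\V(\alpha)+\delta\min(|\eta|,|\eta|^2)}{\hbar}\Big).
\]
If $d\V$ vanishes at $\alpha$ on a linear subspace $N_0$, then for some $C_0>0$ independent of $X$
\[
\int_{N_0}XF(\beta+i\eta)\,d\eta=\big(\chi_\alpha(X)+o(1)\big)\,C_0\,\hbar^{\dim N_0/2}\,e^{-\V(\alpha)/\hbar}.
\]
\end{lemma}
\begin{proof}
Evaluate (\ref{eqG}) at $\theta+\hbar/2$ and replace $\sinh(\hbar t)$ by $\hbar t$. The result is $-\Lambda(\theta)/\hbar$, since it vanishes at $0$ and $\pi$ and has second derivative $\cot\theta/\hbar$. As $0\leq 1/u-1/\sinh u\leq u/6$ for $u>0$, we obtain
\begin{equation}\label{eqAsymptotics}
\log G\big(\theta+\hbar(s+\tfrac12)\big)=-\Lambda(\theta)/\hbar+s\log(2\sin\theta)+O\big(\hbar(1+|\theta|)\big)
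\end{equation}
for bounded real $s$, uniformly in closed substrips of $0<\Re\theta<\pi$.

For one tetrahedron put $\theta_j=\alpha_j+i\eta_j$ with $\eta_1+\eta_2+\eta_3=0$, and let $\psi(\eta)=\Re\sum\Lambda(\theta_j)$. The derivative of $\Re\Lambda(\theta_j)$ in $\eta_j$ is $\arg\sin\theta_j$. Hence $\psi=\sum(\frac\pi2-\alpha_j)|\eta_j|+O(1)$. If, say, $|\eta_3|=|\eta_1|+|\eta_2|$, this reads
\begin{equation}\label{eqGrowth}
\psi(\eta)=\alpha_2|\eta_1|+\alpha_1|\eta_2|+O(1).
\end{equation}
So $\psi$ attains a minimum. At a minimum the three numbers $\sin\theta_j$ have the same argument. By the law of cosines all $\cos\theta_j$ are then real, which forces $\eta=0$. The Hessian of $\psi$ at $0$ is positive definite by Proposition~\ref{propCR}. This gives the bound. The second assertion follows from (\ref{eqAsymptotics}) by substituting $\eta=\sqrt\hbar\,\eta'$ and using dominated convergence.
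\end{proof}

\begin{lemma}\label{lemmaAnnihilator}
The left ideal of operators in $\T$ that kill $F$ for all small $\hbar$ is generated by the $D^\pm$.
\end{lemma}
\begin{proof}
Modulo the left ideal of $x+y-1$, every monomial in $x,y$ is an $\mathscr{O}$-linear combination of the $x^j$, $j\in\mathbb{Z}$, and the $y^{-j}$, $j>0$. It suffices to show that the products of these, over all tetrahedra and both signs, give $\mathscr{O}$-independent functions when applied to $F$. Divide by $F$ and let $\hbar\to0$. We obtain the products of the functions $z^j$ and $(1-z)^{-j}$ in the $2n$ independent variables $z=e^{\pm i\theta_1}\sin\theta_2/\sin(\theta_1+\theta_2)$, and these are linearly independent.
\end{proof}

Let $\varepsilon$ be a formal variable with $q=e^\varepsilon$, and put
\[
R=\Qb[[\varepsilon,K_1-1,\dots,K_{2n}-1]],\qquad A=R\otimes_{\mathscr{O}[\mathscr{N}]}\T=\bigoplus_{k\in\mathbb{Z}^{2n}}R\,L^k,
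\]
\[
\mathscr{M}=R\otimes_{\mathscr{O}[\mathscr{N}]}\T F=A\Big/\sum AD^\pm .
\]
The ring $R$ is a completion of $\mathscr{O}[\mathscr{N}]$, so it is flat over it. Conjugation by a monomial is a continuous automorphism of $R$, which makes $A$ a ring. A critical point $\chi$ extends to $A$ and to $\mathscr{M}$ by taking constant terms in $R$.

Call $g\in\mathscr{M}$ an \textit{eigenvector at $\chi$} if $\chi(g)\neq0$ and for every monomial $X$ there is $u_X\in R$ with $Xg=u_Xg$. Then $\chi(u_X)=\chi(X)$, so $u_X$ is a unit. The next lemma is proved in the Appendix.

\begin{lemma}\label{lemmaEigenvector}
At a non-degenerate critical point there is an eigenvector $g$. It is unique up to a unit of $R$, and the $R$-module $Rg$ is free.
\end{lemma}

Let $\Bbbk$ be the field of fractions of $\mathscr{O}$, regarded as a subfield of $\widehat\Bbbk=\Qb((\varepsilon))$. For $r\in R$, let $\overline r\in\widehat\Bbbk$ be its value at $K_1=\dots=K_{2n}=1$. From now on $\hbar$ is rational, and equalities are meant for all sufficiently small $\hbar$. The number $e^{i\hbar}$ is transcendental, so each $\hbar$ gives an embedding $\Bbbk\subset\mathbb{C}$.

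Fix $\theta^0\in\mathscr{G}$ and put $\beta=(1+\hbar/\pi)\theta^0$. A family of monomials $X=X_\hbar$ \textit{tends to} $\alpha\in\mathscr{P}$ if
\[
\theta^0+\hbar(k^++k^-)\to\alpha\qquad\text{and}\qquad\hbar(k^+-k^-)\to0 .
\]
Such a family exists for every $\alpha\in\mathscr{P}$, whether or not $\alpha$ lies in $\mathscr{G}$. For a fixed $B\in\T$ the integral
\[
Z(XB)=\int_N(XBF)(\beta+i\eta)\,d\eta
\]
converges by Lemma~\ref{lemmaEstimate}, and $Z(K_jXB)=Z(XB)$ by Cauchy's theorem. Hence, for a finite sum $f=\sum r_l\otimes B_lF\in\mathscr{M}$, the element
\[
Z(Xf)=\sum_l\overline{Xr_lX^{-1}}\otimes Z(XB_l)\ \in\ \widehat\Bbbk\otimes_\Bbbk\mathbb{C}
\]
is well defined. No convergence of the series $r_l$ is involved.

\begin{lemma}\label{lemmaJ}
For an eigenvector $g$ as in Lemma~\ref{lemmaEigenvector}, the element $J_\hbar(g)=\overline{u_X}^{\,-1}Z(Xg)$ does not depend on the family $X$, on its limit $\alpha$, or on $\theta^0$. For a unit $r\in R$ we have $J_\hbar(rg)=\overline r\,J_\hbar(g)$.
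\end{lemma}
\begin{proof}
Let $B$ be one of the $x^\pm,y^\pm$ or their inverses. From $Bg=u_Bg$ we get
\[
Z(XBg)=\overline{Xu_BX^{-1}}\;Z(Xg),\qquad u_{XB}=(Xu_BX^{-1})\,u_X .
\]
So $X$ and $XB$ give the same value. These equalities use only a fixed finite set of integrands. By Lemma~\ref{lemmaEstimate}, for small $\hbar$ they hold simultaneously for all $X$ such that $\theta^0+\hbar(k^++k^-)$ lies in a given compact subset of $\mathscr{P}$ and $\hbar(k^+-k^-)$ is small. As $\mathscr{P}$ is convex, two families can be joined by such steps, staying close to the segment between their exponents. A scalar factor in $X$ cancels. A small change of $\theta^0$ is a shift of the contour, and $\mathscr{G}$ is connected. Finally, the eigenvalue of $X$ on $rg$ is $(XrX^{-1})\,u_X\,r^{-1}$, which gives the last assertion.
\end{proof}

Define $v(\tau,\chi)\in[-\infty,\infty]$ as the supremum of the numbers $v$ for which
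\begin{equation}\label{eqRate}
J_\hbar(g)=\sum_l p_l\otimes z_l(\hbar),\qquad z_l(\hbar)=O(e^{-v/\hbar}),
\end{equation}
with finitely many $p_l\in\widehat\Bbbk$ independent of $\hbar$. By Lemmas~\ref{lemmaEigenvector} and~\ref{lemmaJ}, it depends only on $\tau$ and the non-degenerate critical point $\chi$.

\bigskip
\textbf{3.2 Proof of Theorem~\ref{thmFilling}.} We first assume that some cusp is unmarked, and follow $v(\tau,\chi)$ along the chain of Lemma~\ref{lemmaChain}. Then we reduce the closed case to this one.

Choose equivariantly, for every lifted cusp, a fixed point of its label. On an essential triangulation this gives each tetrahedron a shape parameter. Call a critical point $\chi$ \textit{geometric} if it is non-degenerate, the $\chi(x^+)$ are the shape parameters for one such choice, and the $\chi(x^-)$ are the conjugates of the shape parameters for a possibly different choice. We prove four statements.
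\begin{itemize}
\item[(i)] If $\alpha$ is an angle structure on $\tau$, then $v(\tau,\chi)\geq\V(\alpha)$ for every non-degenerate $\chi$.
\item[(ii)] If $\tau_0$ is a geometric triangulation of $\wM$ with angles $\alpha_0$, then $\chi_{\alpha_0}$ is a geometric critical point and $v(\tau_0,\chi_{\alpha_0})\leq\Vol\wM$.
\item[(iii)] Under a 3--2 move between essential triangulations, geometric critical points correspond bijectively, and $v$ is preserved.
\item[(iv)] For a filling move $\tau\to\tau'$ in the chain and a geometric $\chi'$, there is a geometric $\chi$ with $v(\tau,\chi)\leq v(\tau',\chi')$.
\end{itemize}

\textit{Proof of} (i). Take $\theta^0=\alpha$ and $X=1$. If $g=\sum r_l\otimes B_lF$, then
\begin{equation}\label{eqJAtAlpha}
J_\hbar(g)=\sum\overline{r_l}\otimes Z(B_l),
\end{equation}
and $Z(B_l)=O(e^{-\V(\alpha)/\hbar})$ by Lemma~\ref{lemmaEstimate}.

\smallskip
\textit{Proof of} (ii). For complex $\theta$ near $\alpha_0$, the map $\theta\mapsto\chi_\theta$ is a local chart of the smooth variety $\{D^\pm=0\}$. On the monomial (\ref{eqMonomial}), $\chi_\theta$ equals the factor in front of $f$, taken at $\hbar=0$, times $\exp(-d\V_\theta(k^++k^-))$. So in this chart the equations $K_j=1$ amount to the linear equations of $\mathscr{G}$ together with $d\V_\theta|_N=0$. By Proposition~\ref{propCR}, $\alpha_0$ is a non-degenerate solution. In particular the values of $\chi_{\alpha_0}$ are algebraic.

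Write $J_\hbar(g)$ as in (\ref{eqJAtAlpha}). Choose a $\Bbbk$-linear map $\ell:\widehat\Bbbk\to\Bbbk$ with $\ell(\overline{r_l})\equiv\overline{r_l}$ modulo $\varepsilon$ for all $l$. To find one, approximate each element of a $\Bbbk$-basis of the span of the $\overline{r_l}$ by an element of $\Bbbk$ to high order, and extend linearly. By Lemma~\ref{lemmaEstimate},
\[
(\ell\otimes1)\,J_\hbar(g)=\big(\chi_{\alpha_0}(g)+o(1)\big)\,C_0\,\hbar^{\dim N/2}\,e^{-\Vol\wM/\hbar},
\]
and $\chi_{\alpha_0}(g)\neq0$. If (\ref{eqRate}) holds, the left side equals $\sum\ell(p_l)z_l(\hbar)$. Here the $\ell(p_l)$ are fixed rational functions of $e^{i\hbar/d}$, so they grow at most like a power of $1/\hbar$. Therefore $v\leq\Vol\wM$.

\smallskip
\textit{Reductions.} Let $\tau\to\tau'$ be a move of either kind. Let $\T^0\subset\T$ be spanned by the monomials with $k^+,k^-\in\nu^\perp$. Since $\nu\in N$ and $h$ is constant on $\mathscr{G}$, the group $\mathscr{N}$ contains monomials $t^+,t^-$ with exponents $(\nu,0)$ and $(0,\nu)$. As $\mathscr{N}$ is commutative, it lies in $\T^0$.

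A monomial of $\T^0$ preserves the hyperplane $h=2(\pi+\hbar)$, and its exponential factor is constant on the fibres of $\rho$. So it descends to a monomial of $\T'$. By the lattice identification of Section~2, this gives a surjective homomorphism $\rho:\T^0\to\T'$ whose kernel is generated by $t^\pm-1$. It maps $\mathscr{N}$ onto $\mathscr{N}'$, and hence $R$ onto $R'$. We say that $\chi$ \textit{lies over} $\chi'$ if $\chi=\chi'\circ\rho$ on $\T^0$.

Fix $\alpha\in\mathscr{P}$ with $h(\alpha)=2\pi$. Let $\Pi$ denote restriction to the hyperplane $h=2(\pi+\hbar)$, with real part near $\alpha$, followed by integration along $i\mathbb{R}\nu$. By Cauchy's theorem, $\Pi f$ is a function of $\rho(\theta)$ for $f\in\T F$, and
\begin{equation}\label{eqPi}
\Pi X=\rho(X)\,\Pi\qquad(X\in\T^0).
\end{equation}
There is a family $X$ of monomials in $\T^0$ tending to $\alpha$. With the base point $\rho(\theta^0)$, the family $\rho(X)$ tends to $\rho(\alpha)\in\mathscr{P}'$. We compute $J_\hbar$ with these families, and normalise the measures on $N$ and $N'$ so that Fubini's theorem holds without a constant.

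\smallskip
\textit{Proof of} (iii). For each sign, the equation $t^\pm=1$ says that the product of the three shapes at the central edge is $1$. It cuts out transversally the space of configurations of five distinct points. The homomorphism $\rho$ gives the usual formulas for the two new shapes as products of the old ones, and these two shapes are coordinates on that space. So lying over is a bijection between geometric critical points.

Each monomial has two degrees $dh(k^+)$ and $dh(k^-)$. For one of the three tetrahedra, multiplication by $x^\pm$ or $y^\pm$ lowers the corresponding degree by one. Since $BF=Bx^\pm F+By^\pm F$, we have $BF\in\T^0F$ for every monomial $B$ with non-negative degrees. Writing $g=u_B^{-1}Bg$ with $B$ of large degrees, we see that $g$ lies in $R\otimes\T^0F$. This is a submodule of $\mathscr{M}$ by flatness.

By Proposition~\ref{propPentagon}, $\Pi F=\sqrt{\pi\hbar}\,F'$. By (\ref{eqPi}), the rule $BF\mapsto\rho(B)F'$ is therefore a well-defined map $\T^0F\to\T'F'$. It extends to $R\otimes\T^0F\to\mathscr{M}'$. The image $g'$ of $g$ satisfies $\chi'(g')=\chi(g)$, and $\rho(B)g'=\rho(u_B)g'$ for all monomials $B\in\T^0$. So $g'$ is an eigenvector at $\chi'$. Fubini's theorem gives $J_\hbar(g)=\sqrt{\pi\hbar}\,J_\hbar(g')$, and (iii) follows.

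\smallskip
\textit{Proof of} (iv). Let the core act by $z\mapsto\lambda z$, where $|\lambda|\neq1$. We may place the vertices of $c$ at $1,\lambda,\lambda^2,\lambda^3$. The tetrahedra $a,b$ are, in some order, the cones over the triangles $(1,\lambda,\lambda^3)$ and $(1,\lambda^2,\lambda^3)$ from one of the fixed points $0,\infty$. Their shape parameters are
\begin{equation}\label{eqShapes}
x_a=\frac{\lambda(\lambda+1)}{\lambda^2+\lambda+1},\qquad x_b=\frac{\lambda+1}{\lambda^2+\lambda+1},\qquad x_c=x_a+x_b
\end{equation}
for one fixed point. For the other one, $x_a$ and $x_b$ are exchanged.

We write the formulas for the sign $+$ and omit the sign. For the sign $-$, replace $i$ and $q$ by their inverses. Put $\mu=xyx=e^{i(2\theta_1-\theta_2)}S_1S_2^2$. Then
\begin{equation}\label{eqMu}
\mu x=q^2x\mu,\qquad \mu F=q^2(x^2-x^3)F,\qquad t=q^{-2}\mu_a\mu_b^{-1}.
\end{equation}
The algebra $\T^0$ is generated by $x_ax_b$, $\mu_a$, $\mu_b$ for both signs, their inverses, and the operators of the other tetrahedra. On the hyperplane $h=2(\pi+\hbar)$, formula (\ref{eqFill}) gives
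\[
a_1+b_1=(\pi+\hbar)+c_1-c_2,\qquad 2a_1-a_2=2(\pi+\hbar)+c_1-2c_2 .
\]
The operators $x_ax_b$ and $\mu_a$ shift $(c_1,c_2)$ by $\hbar(1,1)$ and $\hbar(2,1)$. Hence
\begin{equation}\label{eqPQ}
P:=\rho(x_ax_b)=-y_cx_c,\qquad Q:=\rho(\mu_a)=q^2\rho(\mu_b)=y_c^2x_c .
\end{equation}

The numbers (\ref{eqShapes}), with $y=1-x$ and $q=1$, satisfy (\ref{eqPQ}). Choosing a fixed point for each sign, we thus obtain four critical points over $\chi'$. Away from $x_a=x_b$, the equation $t=1$ cuts out transversally the smooth conic $x_a^2+x_ax_b+x_b^2=x_a+x_b$. It is parametrised by $\lambda$, and $dx_c/d\lambda\neq0$ for $\lambda\neq\pm1$. So the four points are non-degenerate, hence geometric. Let $\chi$ be one of them, and let $g$ be an eigenvector at $\chi$.

Let $X\mapsto X^*$ be the automorphism of $\T$ that exchanges $x_a^+,y_a^+$ with $x_b^+,y_b^+$. Define involutions $\sigma=\sigma^+$ of $\T$ and of $\T F$ by
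\[
\sigma(X)=x_ax_b^{-1}\,X^*\,x_bx_a^{-1},\qquad \sigma(XF)=x_ax_b^{-1}\,X^*F .
\]
The second is well defined by Lemma~\ref{lemmaAnnihilator}, and $\sigma(Xf)=\sigma(X)\sigma(f)$. By (\ref{eqMu}), $\sigma$ fixes $x_ax_b$, sends $\mu_a$ to $t^{-1}\mu_a$, and sends $t$ to $t^{-1}$. So it multiplies each monomial of $\T^0$ by a power of $t$. Consequently $\sigma$ acts on $R$ and on $\mathscr{M}$, and $\rho\sigma=\rho$. Define $\sigma^-$ likewise, and put
\[
\mathscr{E}=(1-\sigma^+)(1-\sigma^-).
\]
The elements $g,\ \sigma^+g,\ \sigma^-g,\ \sigma^+\sigma^-g$ are eigenvectors at the four points over $\chi'$. For a monomial $X\in\T^0$ they all have the same $\overline{u_X}$.

The main point is the following filling identity:
\begin{equation}\label{eqFillingIdentity}
\Pi\,\mathscr{E}F=C_\hbar\,F',\qquad\text{where }C_\hbar\in\mathbb{C}^\times\text{ and }\hbar\log|C_\hbar|\to0 .
\end{equation}
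Antisymmetrising in this way is suggested by the Dehn filling formulas of complex Chern--Simons theory, cf.\ \cite{GY}.

To prove (\ref{eqFillingIdentity}), we may ignore the other tetrahedra. Put
\[
f_{j,l}=\Pi\,\mathscr{E}\,(x_a^+)^{j+1}(x_a^-)^{l+1}F .
\]
Fix $l$, and suppress it together with the operators of sign $-$. Then $f_j=\Pi\,x_a(x_a^j-x_b^j)F$. Multiply the middle identity of (\ref{eqMu}) on the left by $x_a^{j+1}$ for $a$, and by $x_ax_b^j$ for $b$. Subtract, and use (\ref{eqPi}) and (\ref{eqPQ}). This gives the first of the relations
\begin{equation}\label{eqRecursion}
q^{-2j-4}Qf_j=f_{j+2}-f_{j+3},\qquad f_0=0,\qquad f_j=-P^jf_{-j},
\end{equation}
and the other two are clear. The cases $j=-2$ and $j=-1$ read
\[
Qf_{-2}=Pf_{-1},\qquad q^{-2}Qf_{-1}=-Pf_{-1}+P^2f_{-2}.
\]
Eliminating $f_{-2}$, we find
\[
f_{-1}=(PQ^{-1}P-q^{-2}P^{-1}Q)\,f_{-1}=(x_c+y_c)\,f_{-1}.
\]
The same holds for the sign $-$. Thus $f=f_{-1,-1}=\Pi\mathscr{E}F$ is killed by $D_c^+$ and $D_c^-$. These two equations determine $S_1f$ and $S_2f$ from $f$. Since $F'$ satisfies them too, the holomorphic function $f/F'$ has period $\hbar$ in $c_1$ and in $c_2$.

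Fix a real $c_2$. Then $f$ is bounded in $\Im c_1$ by Lemma~\ref{lemmaEstimate}, while $1/F'=O(e^{\pi|\Im c_1|/\hbar})$ by (\ref{eqAsymptotics}) and (\ref{eqGrowth}). A non-constant Fourier mode grows at least like $e^{2\pi|\Im c_1|/\hbar}$ in one direction, so $f/F'$ does not depend on $c_1$. Likewise it does not depend on $c_2$. It is therefore a constant $C_\hbar$. By Cauchy's theorem this constant does not depend on the choice of $\alpha$.

To estimate it, use (\ref{eqShapes}) with an auxiliary value of $\lambda$ near $e^{2\pi i/3}$, chosen so that $\arg x_b$ is near $\pi/6$. Then $a$ and $b$ are positively oriented, with angles near $(\frac{5\pi}6,\frac\pi6,0)$ and $(\frac\pi6,\frac{5\pi}6,0)$. The argument and the modulus of the equation $\mu_a=\mu_b$ show that at these angles $h=2\pi$ and $d\V(\nu)=0$. The operator $\mathscr{E}$ multiplies $F$ by $\prod_\pm(1-x_a^\pm/x_b^\pm)$, whose value here is $|1-\lambda|^2\neq0$. Lemma~\ref{lemmaEstimate} gives
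\[
\lim_{\hbar\to0}\hbar\log|C_\hbar|=\Vol c-\Vol a-\Vol b .
\]
The left side does not depend on $\lambda$. As $\lambda\to e^{2\pi i/3}$, the third angles of $a$, $b$, $c$ tend to zero, and so do their volumes. This proves (\ref{eqFillingIdentity}).

The monomials $(x_a^+)^{j+1}(x_a^-)^{l+1}$ span $\T$ over $\T^0$. By (\ref{eqRecursion}), every $f_{j,l}$ lies in $\T'f_{-1,-1}$. So $\phi=C_\hbar^{-1}\Pi\mathscr{E}$ maps $\T F$ to $\T'F'$, and $\phi X=\rho(X)\phi$ for $X\in\T^0$. It extends to $\mathscr{M}\to\mathscr{M}'$. For $g'=\phi(g)$ we get $\rho(X)g'=\rho(u_X)g'$.

We check that $\chi'(g')\neq0$. The numbers $\chi(x_a(x_a^j-x_b^j))$ satisfy (\ref{eqRecursion}) with $q,P,Q$ replaced by $1,\chi'(P),\chi'(Q)$. Hence
\[
\chi'(g')\,\chi(\mathscr{E}F)=\chi(\mathscr{E}g).
\]
An eigenvector at one critical point vanishes at any other one, since the two points agree on $R$ and differ on some monomial. So $\chi(\mathscr{E}g)=\chi(g)\neq0$, and $g'$ is an eigenvector at $\chi'$. By Fubini's theorem,
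\[
C_\hbar\,J_\hbar(g')=J_\hbar(g)-J_\hbar(\sigma^+g)-J_\hbar(\sigma^-g)+J_\hbar(\sigma^+\sigma^-g).
\]
Thus $v(\tau',\chi')$ is at least the smallest of the four values of $v(\tau,\cdot)$, which proves (iv).

\smallskip
\textit{The case of an unmarked cusp.} Passing to a finite cover multiplies both sides of the inequality by the degree, so we may use Lemma~\ref{lemmaChain}. Start with the critical point of (ii) and go backwards along the chain by (iii) and (iv). We arrive at a geometric critical point $\chi$ of $\tau$ with $v(\tau,\chi)\leq\Vol\wM$. By (i), $\V(\alpha)\leq\Vol\wM$.

\smallskip
\textit{The closed case.} Let $U$ be one of the filling solid tori. By Proposition~\ref{propCovers}, there are covers of $\wM$ of arbitrarily large finite degree $m$ in which $U$ has a homeomorphic lift $U_m$. Let $W_m$ be the complement of the interior of $U_m$. It is the filling obtained by unmarking one cusp of the lifted triangulation. By Lemma~\ref{lemmaAtoroidal} it is irreducible and atoroidal. It is not Seifert fibred, since it has a hyperbolic filling. So $W_m$ is hyperbolic by Thurston's theorem, and the case already proved gives
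\begin{equation}\label{eqDrilled}
m\,\V(\alpha)\leq\Vol W_m .
\end{equation}

We bound the right side by the Gromov--Thurston formula $\Vol=v_3\|\cdot\|$, where $v_3=3\Lambda(\pi/3)$ and $\|\cdot\|$ is the simplicial volume \cite[Chapter~6]{Thurston}. Let $\zeta$ be any real fundamental cycle of $\wM$. Let $\zeta_0$ be the fundamental cycle of a triangulation in which $U$ is a subcomplex, and write $\zeta-\zeta_0=\partial\xi$. Lift these chains to the cover, and split $\tilde\xi=\xi_1+\xi_2$, where $\xi_1$ consists of the simplices meeting $U_m$. Since $U_m$ is the image of a fixed compact subset of $\mathbb{H}^3$, the $\ell^1$-norm of $\xi_1$ is bounded independently of $m$. From the cycle
\[
\tilde\zeta-\partial\xi_1=\tilde\zeta_0+\partial\xi_2
\]
subtract the part of $\tilde\zeta_0$ lying in $U_m$. The right side shows that the result is a relative fundamental cycle of $W_m$. The left side shows that its norm is at most $m|\zeta|_1+O(1)$. Dividing (\ref{eqDrilled}) by $m$ and letting $m\to\infty$, we obtain $\V(\alpha)\leq v_3|\zeta|_1$. The infimum over $\zeta$ gives $\V(\alpha)\leq\Vol\wM$.

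\smallskip
Finally, if equality holds, then $\alpha$ maximises $\V$ on the relatively open set $\mathscr{P}\cap\mathscr{G}$. So it is critical, and Proposition~\ref{propCR} applies. The converse is clear.~$\square$

\bigskip
\textbf{3.3 Proof of Theorem~\ref{thmTruncated}.} We construct an angle structure for the double of $Y$. The two octahedra used below are those by which G.~Leibon interpreted the Murakami--Yano formula, see \cite{Mohanty}.

The double $Y\cup\overline Y$ is a closed hyperbolic manifold of volume $2\Vol Y$. The doubled edges form a link in it. Let $M$ be the exterior of this link, marked by the meridians. A truncated tetrahedron with its six long edges removed is, topologically, an ideal octahedron. So $M$ is divided into ideal octahedra, one in $Y$ and one in $\overline Y$ for each $T_j$.

Orient the edges of the triangulation of $Y$. Let $T$ be one of the $T_j$, and let $T^\sharp$ be the projective tetrahedron from which it is cut. Each edge of $T^\sharp$ meets the sphere at infinity twice. Let $O$ be the convex hull of the six forward points, and $O^*$ that of the six backward points. Each is a convex ideal octahedron, obtained from $T^\sharp$ by cutting off the four corners. Use $O$ for the octahedron in $Y$ and $O^*$ for the one in $\overline Y$. Divide each into four ideal tetrahedra around a diagonal. This gives a positive angle assignment on an ideal triangulation of $M$.

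Let $p$ be a vertex of $T^\sharp$. The reflection in its polar plane preserves the three faces at $p$, and it reverses every hyperbolic line directed at $p$. It therefore exchanges the planes cutting off the corner at $p$ for $O$ and for $O^*$, and it takes the side containing $O$ to the side not containing $O^*$. This has two consequences.

First, the dihedral angles of $O$ and $O^*$ at corresponding edges add up to $\pi$. Each edge of the octahedral decomposition lies in two such pairs, so its angle sum is $2\pi$. The same is true of the diagonals.

Second, the signed volumes between the polar plane and the two cutting planes, inside the cone at $p$, are opposite. They are finite, as the regions lie in an ideal prism. Summing over the four vertices gives $\Vol O+\Vol O^*=2\Vol T$.

Now let $e$ be an edge of $T$ with dihedral angle $\theta$, and put its forward point at infinity in the upper half-space model. The cross-section of $O$ at this point is a convex Euclidean quadrilateral. Two of its opposite sides lie on the faces of $T$ through $e$. Their lines meet at the angle $\theta$, beyond the side belonging to the initial vertex of $e$. The meridian of $e$ enters through one of these two sides and leaves through the other, which contributes $\pm\theta$ to its holonomy. The sign is determined by the orientation of $e$, so it is the same for all tetrahedra around $e$. Hence the suitably oriented meridian has holonomy $2\pi$.

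We have obtained an angle structure of volume $2\sum\Vol T_j$, and Theorem~\ref{thmFilling} gives the inequality.

If equality holds, the given angles maximise $\sum\Vol T_j$ among all admissible choices. By the Schl\"afli formula, the derivative of $\Vol T_j$ in a dihedral angle is minus half the length of that edge. So identified edges have equal lengths. A right-angled hexagon is determined by three alternate sides, so the faces match isometrically. The $T_j$ thus give a hyperbolic metric with geodesic boundary, which is the metric of $Y$ by Mostow rigidity. The converse is clear.~$\square$

\section{An explicit bound}

Suppose that $Y$ is as in Theorem~\ref{thmTruncated} and has an ideal triangulation with $n$ tetrahedra, in which every edge has valence at least $k\geq7$. Give each edge the dihedral angle $2\pi$ divided by its valence. By the Schl\"afli formula, each $T_j$ has volume at least that of the regular truncated tetrahedron with angle $2\pi/k$. With the formula for the latter \cite{Miyamoto}, Theorem~\ref{thmTruncated} gives
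\[
\Vol Y\ \geq\ n\left(8\,\Lambda\Big(\frac\pi4\Big)-3\int_0^{2\pi/k}\mathrm{arccosh}\,\frac{\cos t}{2\cos t-1}\,dt\right).
\]
Equality holds exactly when all valences equal $k$. One does not need to know whether the triangulation is geometric.

\section*{Appendix}

\textbf{The eigenvector $g$ from Section~3.1}

We prove Lemma~\ref{lemmaEigenvector}. Number the operators $D^\pm$ as $D_1,\dots,D_{2n}$. They commute with each other. The element $g$ is a deformation of a classical determinant attached to a simple zero of a system of polynomials, cf.\ \cite{SS}.

\textit{A formal solution.} Embed $A$ in the formal Weyl algebra $\widetilde A=\Qb[[\varepsilon,\xi,\eta]]$ with $[\eta_j,\xi_l]=2\varepsilon\delta_{jl}$, by $K_j=e^{\xi_j}$ and $L_j=\chi(L_j)e^{\eta_j}$. Then $R=\Qb[[\varepsilon,\xi]]$. By non-degeneracy, the $\xi_j$ and $D_l$ form a system of coordinates in the commutative ring $\widetilde A/\varepsilon\widetilde A$.

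Consider the Koszul complex of the left multiplications by the $D_l$ on $\widetilde A$, and the inclusion of $R$ in its term of degree zero. Modulo $\varepsilon$ this is a quasi-isomorphism. All terms are $\varepsilon$-adically complete and have no $\varepsilon$-torsion, so it is a quasi-isomorphism. Thus the right module $\widetilde A/\sum D_l\widetilde A$ is free over $R$, with the class $[1]$ as a basis.

Hence there are units $r_j\in R$ such that $Y_j=L_jr_j$ satisfies $[1]Y_j=[1]$. We have $Y_jY_l=Y_lY_j\,r$ for some $r\in R$, and applying this to $[1]$ gives $r=1$. So the $Y_j$ commute, and $A=\bigoplus_kY^kR$. The kernel of the map $a\mapsto[1]a$ on $A$ is therefore $\sum(Y_j-1)A$. In particular,
\[
D_l=\sum_j(Y_j-1)\,E_{jl},\qquad E_{jl}\in A .
\]
Since $\chi(Y_j)=1$, the number $\chi(E_{jl})$ is the value at $\chi$ of $L_j\,\partial D_l/\partial L_j$. So the matrix $\chi(E)$ is invertible.

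\textit{Existence.} Form the Koszul complexes of free right $A$-modules given by left multiplication by the $D_l$ and by the $Y_j-1$. The second is exact in positive degrees, also modulo $\varepsilon$, because $A=\bigoplus Y^kR$. So the identity in degree $0$ and the matrix $E$ in degree $1$ extend to a chain map from the first complex to the second. In the top degree this map is left multiplication by some $B\in A$. Commutativity of the top square says that
\[
(Y_j-1)\,B\in\sum_lAD_l\qquad\text{for all }j .
\]
So the class $g$ of $B$ in $\mathscr{M}$ is fixed by all $Y_j$, and $Ag=Rg$.

The ring $A/\varepsilon A$ is commutative, and over it the exterior powers of $E$ give another such chain map. The two maps are homotopic. Hence $B\equiv\det E$ modulo $\varepsilon$ and the $D_l$, and $\chi(g)=\det\chi(E)\neq0$.

\textit{Uniqueness.} Let $g_1$ be another eigenvector at $\chi$, and let $f$ be its image in $\mathscr{Q}=\mathscr{M}/Ag$. The module $\mathscr{Q}/\varepsilon\mathscr{Q}$ is cyclic over the commutative ring $A/\varepsilon A$, and $B$ kills its generator. So $B\,\varepsilon^k\mathscr{Q}\subset\varepsilon^{k+1}\mathscr{Q}$ for all $k$. On the other hand, $Bf=uf$ for some $u\in R$ with $\chi(u)=\chi(B)\neq0$, and such a $u$ is a unit. It follows that $f\in\varepsilon^k\mathscr{Q}$ for all $k$.

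The ring $A$ is a skew Laurent polynomial ring over $R$, so it is Noetherian. Hence the $\varepsilon$-power torsion of $\mathscr{Q}/Af$ is killed by some $\varepsilon^k$. Write $f=\varepsilon^{k+1}f_1$. Then $\varepsilon^kf_1\in Af=Rf$, so $f\in\varepsilon Rf$, and therefore $f=0$. Thus $g_1=rg$ with $r\in R$, and $r$ is a unit since $\chi(g_1)\neq0$.

\textit{Freeness.} The module $\T F$ has no $\mathscr{O}$-torsion, so by flatness $\mathscr{M}$ has no $\varepsilon$-torsion. Let $I\subset R$ be the annihilator of $g$. Then $\varepsilon r\in I$ implies $r\in I$. Since $L_jg$ is a unit multiple of $g$, the ideal $I$ is stable under $K_j\mapsto q^2K_j$. Consequently its image in $R/\varepsilon R$ is stable under the derivations $K_j\,\partial/\partial K_j$. An ideal of a power series ring in characteristic zero with this property is zero or the whole ring. As $g\neq0$, it is zero. So $I=\varepsilon I$, and $I=0$.~$\square$

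\end{document}
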